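\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\re}{Re}

\title{Hardy--Littlewood inequalities for arbitrary frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hardy--Littlewood coefficient inequalities for $H^p$,
$0<p<1$, hold for every increasing sequence of frequencies, with each
frequency replaced by its position in the sequence. The constants depend
only on $p$, and the exponents are optimal. This extends the theorem of
McGehee, Pigno and Smith from $p=1$ to the range where duality is not
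available. When the moduli of the coefficients are completely monotone,
we also find the exact extremizers: consecutive frequencies and equal
phases minimize the $H^p$ norm for $0<p<2$ and maximize it for $2<p<4$.
Both results come from one Hilbert space inequality for the Mahler
measure of $t^2+|f|^2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The coefficient problem}
Let $m$ be normalized Lebesgue measure on the unit circle $\T$. For a
function $f$ analytic in the unit disk and $p>0$, put
\[
\|f\|_p^p=\sup_{r<1}\int_\T|f(rz)|^p\,dm(z).
\]
The Hardy space $H^p$ consists of the functions for which this is finite,
and in that case it equals the integral of $|f|^p$ over $\T$. Throughout
the paper,
\begin{equation}
f(z)=\sum_{k\ge1}c_kz^{n_k},
\qquad 0\le n_1<n_2<\cdots,
\label{eq:series}
\end{equation}
where the $n_k$ are integers and some of the $c_k$ may vanish.

For consecutive frequencies, $n_k=k-1$, Hardy and Littlewood proved that
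\begin{align}
\sum_{k\ge1}k^{p-2}|c_k|^p&\le C_p\|f\|_p^p, && 0<p\le2,
\label{eq:HL}\\
|c_k|&\le C_p\,k^{1/p-1}\|f\|_p, && 0<p\le1;
\label{eq:pointwise}
\end{align}
see \cite{HL27} and \cite[Chapter 6]{Du}, and see \cite{BS} for best
constants in \eqref{eq:pointwise} for the first few coefficients. Applied
to a general series \eqref{eq:series}, these inequalities have $n_k+1$ in
place of $k$, and they lose their force when the frequencies grow quickly.
The problem is whether they remain true as written, with constants that
do not depend on the frequencies.

For $1<p\le2$, inequality \eqref{eq:HL} does remain true. This is a case of
Paley's theorem on uniformly bounded orthonormal systems
\cite[Chapter XII]{Zy}, and the order of the frequencies plays no role.
At $p=1$ the order matters, and the inequality
\begin{equation}
\sum_{k\ge1}\frac{|c_k|}k\le C\|f\|_1
\label{eq:MPS}
\end{equation}
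is the theorem of McGehee, Pigno and Smith \cite{MPS}. It implies
Littlewood's conjecture on the $L^1$ norm of exponential sums, which was
proved independently by Konyagin \cite{Ko}. The proof in \cite{MPS} and its
refinements, for which we refer to \cite{BG,JS}, pair $f$ with a bounded
test function. Such a pairing says nothing for $p<1$, since $L^p(\T)$ then
has no nonzero continuous linear functionals. To our knowledge the range
$0<p<1$ has not been treated, and it is the main subject of this paper.

There is also an exact form of the problem. Fix the moduli $\gamma_k=|c_k|$
and set
\begin{equation}
F(z)=\sum_{k\ge1}\gamma_kz^{k-1}.
\label{eq:F}
\end{equation}
The functions $f$ and $F$ have the same $H^2$ norm. If $F$ is the more
concentrated of the two, one expects $\|f\|_p\ge\|F\|_p$ for $p<2$ and the
reverse inequality for $p>2$. When $p=1$ and the nonzero coefficients
equal one, this is the strong Littlewood conjecture \cite{HL48}, for which
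proofs have recently been given in \cite{Al,SL}. When only the phases are
changed and $p>2$, it is the majorant problem of Hardy and Littlewood
\cite{HL35}. For even integers $p$, comparisons of this kind reduce to
counting solutions of linear equations \cite{Ga,HL35}. For every other
$p>2$ the majorant inequality fails for general coefficients
\cite{Bo,GR,MS}, so some condition on $(\gamma_k)$ is needed.

\subsection{Motivation behind the logarithmic mean -- the geometric series}
\label{sec:motivation}
We measure the size of $f$ at the level $t>0$ by
\begin{equation}
N_f(t)=\int_\T\log\Bigl(1+\frac{|f|^2}{t^2}\Bigr)\,dm.
\label{eq:N}
\end{equation}
Thus $t^2e^{N_f(t)}$ is the Mahler measure of $t^2+|f|^2$. If $f\ne0$
belongs to some $H^p$, then $N_f$ is finite and continuous, and it
decreases strictly from $\infty$ to $0$. Write
\[
A_p=\frac{\pi}{|\sin(\pi p/2)|}.
\]
Integration by parts, the formula
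$\int_0^\infty u^{q-1}(1+u^2)^{-1}\,du=A_q/2$ for $0<q<2$, and Tonelli's
theorem give
\begin{align}
p\int_0^\infty N_f(t)\,t^{p-1}\,dt&=A_p\int_\T|f|^p\,dm,
&&0<p<2,
\label{eq:mellin}\\
p\int_0^\infty\Bigl(\frac{\|f\|_2^2}{t^2}-N_f(t)\Bigr)t^{p-1}\,dt
&=A_p\int_\T|f|^p\,dm,
&&2<p<4,\quad f\in H^2.
\label{eq:mellin2}
\end{align}
A lower bound for $N_f$ therefore gives information on all these norms at
once, and $p=1$ is not a special value.

The use of this Mahler measure, integrated in $t$, to estimate the $L^1$
norm of an exponential sum is not ours. It appears in the recent work on
the strong Littlewood conjecture; see \cite{Al} and \cite[Section 3]{SL}.

The geometric series shows what lower bound to look for. For
$F(z)=1/(1-z)$, Jensen's formula gives
\[
N_F(t)=\int_\T\log\bigl(|1-z|^2+t^{-2}\bigr)\,dm
=2\operatorname{arsinh}\frac1{2t}.
\]
The $k$th partial sum of $F$ has maximum $k$, and $N_F(k)$ is of order $1/k$.
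We shall see that every series \eqref{eq:series} behaves at least this
well. At the level $(k\sum_{j\le k}|c_j|^2)^{1/2}$, the mean $N_f$ is at least
$1/(3k)$, whatever the frequencies and the remaining coefficients are.

\subsection{The main results}
For a series \eqref{eq:series}, write
\[
s_k=\Bigl(\sum_{j\le k}|c_j|^2\Bigr)^{1/2},
\qquad
c_k^*=\max_{j\le k}|c_j|.
\]

\begin{theorem}[Arbitrary frequencies]
\label{thm:main}
Let $0<p<2$ and let $f\in H^p$ be given by \eqref{eq:series}. Then
\begin{equation}
\frac1{2-p}\sum_{k\ge1}k^{p-2}|c_k|^p
\le\sum_{k\ge1}k^{p/2-2}s_k^p
\le6A_p\|f\|_p^p.
\label{eq:main}
\end{equation}
If $0<p<1$, then also
\begin{equation}
\sum_{k\ge1}k^{p-2}(c_k^*)^p\le\frac{24A_p}{1-2^{p-1}}\,\|f\|_p^p.
\label{eq:main-max}
\end{equation}
In particular, \eqref{eq:HL} and \eqref{eq:pointwise} hold for all increasing
frequencies, with constants depending only on $p$.
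\end{theorem}

At $p=1$ this recovers \eqref{eq:MPS}. The powers of $k$ are optimal, as
Section~\ref{sec:exponents} shows, but we make no such claim for the
constants. For consecutive frequencies, \eqref{eq:main-max} is known; it is
the inequality that describes the solid hull of $H^p$ in the work of
Jevti\'c and Pavlovi\'c \cite{JP}.

Inequality \eqref{eq:main-max} transfers a whole family of estimates. Let
$0<p<1$ and $p\le q<\infty$. Duren and Shields \cite{DS} proved that a
sequence $(\lambda_k)$ multiplies the Taylor coefficients of every $H^p$
function into $\ell^q$ if and only if
\begin{equation}
\sum_{k\le K}k^{q/p}|\lambda_k|^q=O(K^q).
\label{eq:DS}
\end{equation}

\begin{cor}[Multipliers]
\label{cor:multipliers}
Let $0<p<1$ and $p\le q<\infty$, and suppose that $(\lambda_k)$ satisfies
\eqref{eq:DS}. There is a constant $C$, independent of the frequencies,
such that every series \eqref{eq:series} satisfies
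\[
\Bigl(\sum_{k\ge1}|\lambda_kc_k|^q\Bigr)^{1/q}\le C\|f\|_p.
\]
\end{cor}

Thus every such multiplier for consecutive frequencies works for all
frequencies. The corresponding statement for $p=1$ is false; see
Section~\ref{sec:exponents}.

Our second theorem concerns the exact problem. Recall that a sequence is
completely monotone if it has the form
\begin{equation}
\gamma_k=\int_{[0,1]}r^{k-1}\,d\mu(r),\qquad k\ge1,
\label{eq:cm}
\end{equation}
with a finite positive measure $\mu$. Examples are $r^{k-1}$ for $0<r\le1$,
the powers $k^{-\beta}$ for $\beta\ge0$, and the coefficients of
$(1-z)^{-\beta}$ for $0<\beta\le1$.

\begin{theorem}[Exact comparison]
\label{thm:exact}
Let $(\gamma_k)$ be given by \eqref{eq:cm}, with $\mu((0,1])>0$. Let $f$ and
$F$ be given by \eqref{eq:series} and \eqref{eq:F}, where $|c_k|=\gamma_k$.
Then
\begin{equation}
\|f\|_p\ge\|F\|_p\quad(0<p<2),
\qquad
\|f\|_p\le\|F\|_p\quad(2<p<4).
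\label{eq:exact}
\end{equation}
If $\|F\|_p<\infty$, equality holds exactly when
$f(z)=\varepsilon z^nF(\omega z^d)$ for some $\varepsilon,\omega\in\T$ and
integers $n\ge0$, $d\ge1$. The second inequality in \eqref{eq:exact} remains
true if we assume only that $|c_k|\le\gamma_k$.
\end{theorem}

In particular, completely monotone sequences have the Hardy--Littlewood
majorant property with constant one for $2<p<4$, even if the frequencies
are moved. Our argument does not cover non-even exponents $p>4$. Nor does it
cover the finite sums in the strong Littlewood conjecture, whose
coefficients are not completely monotone.

\subsection{Outer functions and the proof strategy}
\label{sec:strategy}
Let $f\in H^p$ for some $p>0$, and fix $t>0$. Define
\begin{equation}
a(z)=\exp\Bigl(-\frac12\int_\T\frac{\zeta+z}{\zeta-z}
\log\Bigl(1+\frac{|f(\zeta)|^2}{t^2}\Bigr)dm(\zeta)\Bigr),
\qquad
b=\frac{fa}t,
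\qquad
\alpha=a(0).
\label{eq:ab}
\end{equation}
Then $a$ is a bounded outer function, $\alpha^{-2}=e^{N_f(t)}$, and
\[
|a|^2+|b|^2=1\quad\text{almost everywhere on }\T.
\]
The function $b$ lies in $H^p$ and has bounded boundary values, so it is
bounded in the disk by Smirnov's theorem \cite[Chapter 2]{Du}. Writing
$\widehat g(n)$ for the Taylor coefficients of $g$, we obtain from
Parseval's identity
\begin{equation}
\sum_{n\ge0}|\widehat b(n)|^2+\sum_{d\ge1}|\widehat a(d)|^2=1-\alpha^2.
\label{eq:parseval}
\end{equation}

When $N_f(t)$ is small, \eqref{eq:parseval} says that $b$ is small and that $a$
is nearly constant. Since $a$ is analytic, the coefficient of $fa$ at $n_k$
involves only $c_1,\dots,c_k$. This one-sided property of outer multipliers is
also the basis of \cite{MPS}. There the multiplier is built from a test
function, while here it is built from $f$.

Section~\ref{sec:level} turns these observations into an inequality at one
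level $t$, with a free test sequence. In Section~\ref{sec:norm} we test with
the first $k$ coefficients of $f$ and sum over the levels, which proves
Theorem~\ref{thm:main}. In Section~\ref{sec:exact} we test with the sequence
that is optimal for $F$. Complete monotonicity makes this sequence positive
and decreasing, and a count of additive quadruples then gives
$N_f\ge N_F$. Section~\ref{sec:exponents} contains the examples.

\section{The estimate at one level}
\label{sec:level}

For a finitely supported sequence $x=(x_j)_{j\ge1}$, put
\begin{equation}
R(f,x)=\sum_{d\ge1}\Bigl|\sum_{i,j:\ n_j-n_i=d}c_i\overline{x_j}\Bigr|^2.
\label{eq:R}
\end{equation}
Only indices $i<j$ occur, so all the sums are finite. For $f\ne0$, define the
levels $\tau_1<\tau_2<\cdots$ by
\[
N_f(\tau_k)=\frac1{3k}.
\]

\begin{prop}[One level]
\label{prop:level}
Let $f\ne0$ be given by \eqref{eq:series} and belong to $H^p$ for some $p>0$.
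For every $t>0$ and every finitely supported $x$,
\begin{equation}
\Bigl|\sum_jc_j\overline{x_j}\Bigr|^2
\le\bigl(e^{N_f(t)}-1\bigr)\Bigl(t^2\sum_j|x_j|^2+R(f,x)\Bigr).
\label{eq:level}
\end{equation}
Moreover, for every $k\ge1$,
\begin{equation}
\sqrt k\,s_k\le\tau_k
\label{eq:sk}
\end{equation}
and
\begin{equation}
c_k^*\le e^{1/6}\Bigl(\int_\T\min(|f|,\tau_k)\,dm
+\frac{\tau_k}{\sqrt3\,k}\Bigr).
\label{eq:ck}
\end{equation}
\end{prop}

\begin{proof}
Let $a$, $b$ and $\alpha$ be as in \eqref{eq:ab}.

\medskip\noindent
\textbf{Step 1: compare coefficients.}
The coefficient of $z^{n_j}$ in the identity $tb=fa$ gives
\begin{equation}
\alpha c_j=t\,\widehat b(n_j)-\sum_{i<j}c_i\,\widehat a(n_j-n_i).
\label{eq:triangular}
\end{equation}
Multiply by $\overline{x_j}$, sum over $j$, and group the terms according to
$d=n_j-n_i$:
\[
\alpha\sum_jc_j\overline{x_j}
=\sum_j\widehat b(n_j)\,t\overline{x_j}
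-\sum_{d\ge1}\widehat a(d)\sum_{n_j-n_i=d}c_i\overline{x_j}.
\]
We apply the Cauchy--Schwarz inequality to the two sums together. By
\eqref{eq:parseval},
\[
\alpha^2\Bigl|\sum_jc_j\overline{x_j}\Bigr|^2
\le(1-\alpha^2)\Bigl(t^2\sum_j|x_j|^2+R(f,x)\Bigr).
\]
Division by $\alpha^2$ gives \eqref{eq:level}.

\medskip\noindent
\textbf{Step 2: test with a partial sum.}
To prove \eqref{eq:sk} we may assume $s_k>0$. Take $x_j=c_j$ for $j\le k$ and
$x_j=0$ for $j>k$, and put $P=\sum_{j\le k}c_jz^{n_j}$. The inner sum in
\eqref{eq:R} involves only indices $i<j\le k$, so it is the Fourier coefficient
of $|P|^2$ at $-d$. Since $\|P\|_\infty\le\sqrt k\,s_k$,
\[
R(f,x)\le\|P\|_4^4\le\|P\|_\infty^2\|P\|_2^2\le ks_k^4.
\]
At the level $t=\sqrt k\,s_k$, inequality \eqref{eq:level} therefore yields
$s_k^4\le(e^{N_f(t)}-1)\,2ks_k^4$. Hence
\[
N_f(\sqrt k\,s_k)\ge\log\Bigl(1+\frac1{2k}\Bigr)
\ge\frac1{2k+1}\ge N_f(\tau_k).
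\]
As $N_f$ is strictly decreasing, \eqref{eq:sk} follows.

\medskip\noindent
\textbf{Step 3: bound a single coefficient.}
Now take $t=\tau_k$. Then $\alpha\ge e^{-1/6}$ and $1-\alpha^2\le1/(3k)$. On $\T$
we have
\[
t|b|=\frac{t|f|}{\sqrt{t^2+|f|^2}}\le\min(|f|,t).
\]
For fixed $j\le k$, the differences $n_j-n_i$ with $i<j$ are distinct positive
integers. Thus \eqref{eq:triangular} and \eqref{eq:parseval} give
\[
\alpha|c_j|\le t\|b\|_1+s_k\sqrt{1-\alpha^2}
\le\int_\T\min(|f|,\tau_k)\,dm+\frac{s_k}{\sqrt{3k}}.
\]
Inserting \eqref{eq:sk}, we obtain \eqref{eq:ck}.
\end{proof}

\section{From one level to the norm}
\label{sec:norm}

The frequencies do not appear in \eqref{eq:sk} and \eqref{eq:ck}. It remains to
control the levels $\tau_k$ by $\|f\|_p$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $f\ne0$.

\medskip\noindent
\textbf{Step 1: sum the levels.}
Given $t>0$, let $k_0$ be the least index with $\tau_{k_0}\ge t$. It exists
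because $\tau_k\to\infty$. Then
\[
\sum_{k:\ \tau_k\ge t}\frac1{3k(k+1)}=\frac1{3k_0}=N_f(\tau_{k_0})\le N_f(t).
\]
Multiplying by $pt^{p-1}$, integrating, and using \eqref{eq:mellin}, we get
\begin{equation}
\sum_{k\ge1}\frac{\tau_k^p}{k(k+1)}\le3A_p\|f\|_p^p.
\label{eq:levels}
\end{equation}

\medskip\noindent
\textbf{Step 2: the range $0<p<2$.}
By \eqref{eq:sk},
\[
k^{p/2-2}s_k^p\le\frac{\tau_k^p}{k^2}\le\frac{2\tau_k^p}{k(k+1)},
\]
so \eqref{eq:levels} proves the second inequality in \eqref{eq:main}. H\"older's
inequality gives $\sum_{j\le k}|c_j|^p\le k^{1-p/2}s_k^p$, and therefore
\[
\sum_{k\ge1}k^{p/2-2}s_k^p
\ge\sum_{j\ge1}|c_j|^p\sum_{k\ge j}k^{p-3}
\ge\frac1{2-p}\sum_{j\ge1}j^{p-2}|c_j|^p.
\]
This is the first inequality.

\medskip\noindent
\textbf{Step 3: the maximal inequality.}
Let $0<p<1$ and put $u_i=\tau_{2^i}$ for $i\ge0$. The sum of $1/(k(k+1))$ over
$2^i\le k<2^{i+1}$ is $2^{-i-1}$, so \eqref{eq:levels} implies
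\begin{equation}
\sum_{i\ge0}2^{-i}u_i^p\le6A_p\|f\|_p^p.
\label{eq:dyadic-levels}
\end{equation}
For $i\ge1$ and $t\ge u_{i-1}$, Chebyshev's inequality gives
\[
m\{|f|>t\}\le\frac{N_f(t)}{\log2}\le\frac{2^{1-i}}{3\log2}\le2^{-i}.
\]
For $t<u_0$ we bound this measure by one. Integrating in $t$, we find
\[
\int_\T\min(|f|,u_\ell)\,dm\le\sum_{i=0}^\ell2^{-i}u_i.
\]
Since $e^{1/6}(1+1/\sqrt3)<2$, it follows from \eqref{eq:ck} that
\[
c^*_{2^\ell}\le2\sum_{i=0}^\ell2^{-i}u_i.
\]
The $p$th power is subadditive, and hence, by \eqref{eq:dyadic-levels},
\begin{equation}
\sum_{\ell\ge0}2^{\ell(p-1)}(c^*_{2^\ell})^p
\le2\sum_{i\ge0}2^{-ip}u_i^p\sum_{\ell\ge i}2^{\ell(p-1)}
\le\frac{12A_p}{1-2^{p-1}}\,\|f\|_p^p.
\label{eq:dyadic}
\end{equation}
Let $B_\ell$ be the set of integers in $(2^{\ell-1},2^\ell]$. On $B_\ell$ we have
$c_k^*\le c^*_{2^\ell}$, and $\sum_{k\in B_\ell}k^{p-2}\le2\cdot2^{\ell(p-1)}$.
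Thus \eqref{eq:dyadic} proves \eqref{eq:main-max}.

Finally,
\[
\frac{k^{p-1}}{1-p}\,|c_k|^p\le\sum_{j\ge k}j^{p-2}(c_j^*)^p,
\]
which gives \eqref{eq:pointwise} for $p<1$. The endpoints $p=1$ in
\eqref{eq:pointwise} and $p=2$ in \eqref{eq:HL} are trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multipliers}]
Condition \eqref{eq:DS} gives
$\sum_{k\in B_\ell}|\lambda_k|^q\le C2^{\ell q(1-1/p)}$. Since $q\ge p$,
\[
\sum_{k\ge1}|\lambda_kc_k|^q
\le C\sum_{\ell\ge0}\bigl(2^{\ell(1-1/p)}c^*_{2^\ell}\bigr)^q
\le C\Bigl(\sum_{\ell\ge0}2^{\ell(p-1)}(c^*_{2^\ell})^p\Bigr)^{q/p},
\]
and \eqref{eq:dyadic} completes the proof.
\end{proof}

\section{The exact comparison}
\label{sec:exact}

In this section $(\gamma_k)$ is as in Theorem~\ref{thm:exact}. It is positive
and nonincreasing. Because $|1-rz|\ge|1-z|/2$ for $0\le r\le1$ and $|z|\le1$,
\begin{equation}
F(z)=\int_{[0,1]}\frac{d\mu(r)}{1-rz}
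\qquad\text{satisfies}\qquad
|F(z)|\le\frac{2\gamma_1}{|1-z|}.
\label{eq:F-bound}
\end{equation}
In particular $F\in H^q$ for every $q<1$. We first find a test sequence for
which nothing is lost when \eqref{eq:level} is applied to $F$.

\begin{lemma}[The optimal test sequence]
\label{lem:optimizer}
Fix $t>0$ and put $E=e^{N_F(t)}-1$. There is a positive, strictly decreasing
sequence $(\xi_k)$ such that
\begin{equation}
\sum_{k\ge1}\gamma_k\xi_k=E,
\qquad
t^2\sum_{k\ge1}\xi_k^2+R_0\le E,
\qquad\text{where}\quad
R_0=\sum_{d\ge1}\Bigl(\sum_{i\ge1}\gamma_i\xi_{i+d}\Bigr)^2.
\label{eq:optimizer}
\end{equation}
\end{lemma}

\begin{proof}
Let $a$, $b$, $\alpha$ be associated with $F$ by \eqref{eq:ab}, and define
\[
X(z)=\sum_{k\ge1}\xi_kz^{k-1}=\frac{b(z)}{t\alpha}.
\]

\medskip\noindent
\textbf{Step 1: the identities for finitely many atoms.}
Suppose first that
\[
F(z)=\sum_{i=1}^L\frac{\mu_i}{1-r_iz},
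\qquad\mu_i>0,\quad0<r_1<\dots<r_L<1.
\]
Then $F$ and $1/a$ are bounded analytic functions, and on $\T$
\[
F\overline X=\frac{|b|^2}{\alpha a}=\frac1{\alpha a}-\frac{\overline a}\alpha.
\]
Comparing the Fourier coefficients at $0$ and at $-d$, $d\ge1$, we obtain
\[
\sum_k\gamma_k\overline{\xi_k}=\alpha^{-2}-1=E,
\qquad
\sum_i\gamma_i\overline{\xi_{i+d}}=-\overline{\widehat a(d)}/\alpha.
\]
Together with \eqref{eq:parseval}, this gives \eqref{eq:optimizer} with
equality, once we know that the $\xi_k$ are real.

\medskip\noindent
\textbf{Step 2: positivity for finitely many atoms.}
The rational function $\Psi(w)=t^2+F(w)F(1/w)$ satisfies $\Psi(w)=\Psi(1/w)$ and
$\Psi(0)=t^2$. Its only poles are simple ones at the points $r_i$ and $1/r_i$.
For $0<w<1$ we have $F(w)>0$ and
\[
F(1/w)=\sum_{i=1}^L\frac{\mu_iw}{w-r_i}.
\]
Thus $\Psi$ tends to $-\infty$ on the left of each $r_i$ and to $+\infty$ on its
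right. With $r_0=0$, it follows that $\Psi$ has a zero $\kappa_i\in(r_{i-1},r_i)$
for each $i$. As $\Psi$ has degree $2L$, its zeros are exactly the $\kappa_i$ and
the $1/\kappa_i$. On $\T$ we have $\Psi=t^2+|F|^2=t^2/|a|^2$, so the outer function
$a$ is
\[
a(z)=\alpha\prod_{i=1}^L\frac{1-r_iz}{1-\kappa_iz}.
\]
Consequently $X=Fa/(t^2\alpha)$ vanishes at infinity and has at most simple
poles, at the points $1/\kappa_i$. We may therefore write
$X(z)=\sum_i\nu_i/(1-\kappa_iz)$. Substituting $z=1/w$ and taking the residue at
$w=\kappa_i$ gives
\[
\kappa_i\nu_i=\frac{F(1/\kappa_i)}{t^2}\,(\kappa_i-r_i)
\prod_{l\ne i}\frac{\kappa_i-r_l}{\kappa_i-\kappa_l}.
\]
Here $F(1/\kappa_i)=-t^2/F(\kappa_i)<0$ and $\kappa_i-r_i<0$, and each quotient in
the product is positive by interlacing. Hence $\nu_i>0$. In other words,
\begin{equation}
\xi_k=\int_{[0,1]}\kappa^{k-1}\,d\nu(\kappa)
\quad\text{for a finite positive measure }\nu.
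\label{eq:xi-cm}
\end{equation}

\medskip\noindent
\textbf{Step 3: pass to a general measure.}
Choose measures $\mu^{(n)}$ of mass $\gamma_1$, each supported on a finite subset
of $(0,1)$, which converge weakly to $\mu$. We mark the associated objects with
the superscript $(n)$. Then $F^{(n)}\to F$ locally uniformly in the disk and
pointwise on $\T\setminus\{1\}$, and all these functions obey the bound
\eqref{eq:F-bound}. By dominated convergence in \eqref{eq:N} and \eqref{eq:ab},
we have $E^{(n)}\to E$, and $X^{(n)}\to X$ locally uniformly. So
$\xi^{(n)}_k\to\xi_k$ for every $k$. The measures $\nu^{(n)}$ have bounded masses
$\xi_1^{(n)}$, and any weak limit point $\nu$ satisfies \eqref{eq:xi-cm}.

Fatou's lemma gives the inequality in \eqref{eq:optimizer}. For the identity we
need a uniform bound on tails. The numbers
$\rho_d=\sum_i\gamma_i^{(n)}\xi^{(n)}_{i+d}$ are nonincreasing in $d$, and
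$\sum_{d\ge1}\rho_d^2\le E^{(n)}$. Since $\gamma^{(n)}$ is nonincreasing,
\[
\sum_{k>d}\gamma_k^{(n)}\xi_k^{(n)}\le\rho_d\le\sqrt{E^{(n)}/d}.
\]
We may therefore pass to the limit in
$\sum_k\gamma_k^{(n)}\xi_k^{(n)}=E^{(n)}$.

Finally, $\nu(\{1\})=0$ because $\xi\in\ell^2$. If $\nu$ were concentrated at $0$,
then $b$ would be constant. The outer function $a$ would have constant modulus
on $\T$, so $a$ and $F=tb/a$ would be constant, contrary to $\gamma_2>0$. Thus
$\nu((0,1))>0$, and \eqref{eq:xi-cm} shows that $(\xi_k)$ is positive and strictly
decreasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We may assume that $f$ belongs to some Hardy space. Indeed, the first inequality
in \eqref{eq:exact} is trivial if $f\notin H^p$. The second is trivial unless
$F\in H^p$, and then $f\in H^2$.

Fix $t>0$, take $E$, $\xi$ and $R_0$ from Lemma~\ref{lem:optimizer}, and put
\[
\varepsilon_k=c_k/\gamma_k\in\T,
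\qquad x_k=\varepsilon_k\xi_k.
\]

\medskip\noindent
\textbf{Step 1: count the quadruples.}
We use a weighted form of the ordering argument for additive energy; compare
\cite{Ga} and \cite[Section 4]{BG}. For $i<j$, list the pairs $(i',j')$ with
\[
i'>i,\qquad n_{j'}-n_{i'}=n_j-n_i
\]
in increasing order as $(i_1,j_1),(i_2,j_2),\dots$. The list may be finite or
empty. Both coordinates increase strictly, so
\begin{equation}
i_l\ge i+l,\qquad j_l\ge j+l,
\qquad\text{and hence}\qquad
\gamma_{i_l}\xi_{j_l}\le\gamma_{i+l}\xi_{j+l}.
\label{eq:order}
\end{equation}
Set
\[
w_{ijl}=\gamma_{i_l}\xi_{j_l}
\re\bigl(\varepsilon_i\overline{\varepsilon_j}\,
\overline{\varepsilon_{i_l}}\varepsilon_{j_l}\bigr),
\]
with $w_{ijl}=0$ if the list has fewer than $l$ entries. Expanding the squares
in \eqref{eq:R} and in \eqref{eq:optimizer} gives
\begin{align*}
R(f,x)&=\sum_{i<j}\gamma_i\xi_j
\Bigl(\gamma_i\xi_j+2\sum_{l\ge1}w_{ijl}\Bigr),\\
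R_0&=\sum_{i<j}\gamma_i\xi_j
\Bigl(\gamma_i\xi_j+2\sum_{l\ge1}\gamma_{i+l}\xi_{j+l}\Bigr).
\end{align*}
By \eqref{eq:order}, the first series is dominated term by term, in absolute
value, by the second. So $R(f,x)$ is finite although $x$ has infinite support,
and it is the limit of the corresponding quantities for the truncations of $x$.
The difference
\begin{equation}
D_t=R_0-R(f,x)
=2\sum_{i<j}\gamma_i\xi_j\sum_{l\ge1}\bigl(\gamma_{i+l}\xi_{j+l}-w_{ijl}\bigr)
\label{eq:discrepancy}
\end{equation}
is a sum of nonnegative terms. It measures the distance from the extremal
configuration with weights supplied by the optimizers. Zelent \cite{Ze} uses a
discrepancy weighted in this way for concentration in the Paley--Wiener space.

\medskip\noindent
\textbf{Step 2: compare the logarithmic means.}
Apply \eqref{eq:level} to the truncations of $x$ and pass to the limit. By
\eqref{eq:optimizer},
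\[
E^2\le\bigl(e^{N_f(t)}-1\bigr)(E-D_t).
\]
Since $E>0$, this forces $E-D_t>0$, and $E^2/(E-D_t)\ge E+D_t$. Therefore
\begin{equation}
e^{N_f(t)}-e^{N_F(t)}\ge D_t\ge0\qquad\text{for every }t>0.
\label{eq:comparison}
\end{equation}

\medskip\noindent
\textbf{Step 3: integrate over the levels.}
Both $f$ and $F$ belong to some Hardy space. By Smirnov's theorem, their $H^p$
norms, finite or not, equal the $L^p$ norms of their boundary values. For
$0<p<2$, the first inequality in \eqref{eq:exact} now follows from
\eqref{eq:comparison} and \eqref{eq:mellin}. For $2<p<4$ and $F\in H^p$, we have
$\|f\|_2=\|F\|_2<\infty$, and the second follows from \eqref{eq:comparison} and
\eqref{eq:mellin2}.

If only $|c_k|\le\gamma_k$, write each $c_k$ as the average of two numbers of
modulus $\gamma_k$. The triangle inequality in $H^p$ then gives
$\|f\|_p\le\|F\|_p$ for $2<p<4$.

\medskip\noindent
\textbf{Step 4: the case of equality.}
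Return to $|c_k|=\gamma_k$ and suppose that $\|f\|_p=\|F\|_p<\infty$ for some
$p\in(0,2)\cup(2,4)$. By Step 3, $N_f(t)=N_F(t)$ for some $t$, and
\eqref{eq:comparison} gives $D_t=0$. Consider the terms of
\eqref{eq:discrepancy} with $(i,j)=(1,2)$. All of them vanish, so the list
attached to this pair is infinite. Since $\xi$ is strictly decreasing,
$j_l=l+2$ for every $l$. Then $l+1\le i_l<j_l$ gives $i_l=l+1$, and the phase
factor in $w_{12l}$ must equal one. Thus
\[
n_{l+2}-n_{l+1}=n_2-n_1,
\qquad
\varepsilon_{l+2}/\varepsilon_{l+1}=\varepsilon_2/\varepsilon_1,
\qquad l\ge1.
\]
This says that $f(z)=\varepsilon_1z^{n_1}F(\omega z^d)$ with $d=n_2-n_1$ and
$\omega=\varepsilon_2/\varepsilon_1$. Conversely, such a function has the same
norms as $F$, because $z\mapsto\omega z^d$ preserves $m$.
\end{proof}

\section{The exponents}
\label{sec:exponents}

The powers of $k$ in Theorem~\ref{thm:main} are optimal already for consecutive
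frequencies. For an integer $K\ge2$, put $r=1-1/K$ and
\[
f_K(z)=\frac{(1-r^2)^{1/p}}{(1-rz)^{2/p}}.
\]
On $\T$, the function $|f_K|^p$ is a Poisson kernel, so $\|f_K\|_p=1$. The binomial
series shows that $|c_k|\asymp_pK^{1/p-1}$ for $K\le k\le2K$. Hence the exponent in
\eqref{eq:pointwise} cannot be lowered. Also, any nonnegative weights for which
$\sum_kv_k|c_k|^p\le C\|f\|_p^p$ always holds must satisfy
\[
\sum_{K\le k\le2K}v_k=O(K^{p-1}).
\]
So the weights in \eqref{eq:main} and \eqref{eq:main-max} cannot be multiplied by
a sequence tending to infinity.

The restriction $p<1$ in \eqref{eq:main-max} is necessary, as the function $f=1$
shows. The transfer of multipliers fails at $p=1$ as well. By Paley's gap
theorem \cite[Chapter 6]{Du}, consecutive frequencies satisfy
\[
\sum_{j\ge0}|c_{2^j}|^2\le C\|f\|_1^2.
\]
Given $J\ge1$, put $M=4^J$ and choose increasing frequencies with $n_{2^j}=jM$ for
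$0\le j\le2J$. This is possible because $2^{j+1}-2^j<M$ for $j<2J$. The polynomial
\[
f(z)=\frac1{J+1}\Bigl(\sum_{j=0}^Jz^{jM}\Bigr)^2
\]
has the form \eqref{eq:series}, and $\|f\|_1=1$. Its $2J+1$ nonzero coefficients
are the numbers $c_{2^j}$, $0\le j\le2J$, and their sum is $J+1$. Therefore
\[
\sum_{j\ge0}|c_{2^j}|^2\ge\frac{(J+1)^2}{2J+1}\longrightarrow\infty
\qquad(J\to\infty).
\]
Thus a multiplier from $H^1$ into $\ell^2$ need not be bounded uniformly in the
frequencies, in contrast with Corollary~\ref{cor:multipliers}.

\begin{thebibliography}{99}

\bibitem{Al} A. E. Alsalem, \emph{A proof of the inverse and strong Littlewood
conjectures}, arXiv:2612.03970 (2026).

\bibitem{BG} T. F. Bloom and B. Green, \emph{Remarks on the inverse Littlewood
conjecture}, arXiv:2602.16482 (2026).

\bibitem{Bo} R. P. Boas, \emph{Majorant problems for trigonometric series},
J. Analyse Math. \textbf{10} (1962/63), 253--271.

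\bibitem{BS} O. F. Brevig and E. Saksman, \emph{Coefficient estimates for $H^p$
spaces with $0<p<1$}, arXiv:1905.09547 (2019).

\bibitem{Du} P. L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, New York,
1970.

\bibitem{DS} P. L. Duren and A. L. Shields, \emph{Coefficient multipliers of $H^p$
and $B^p$ spaces}, Pacific J. Math. \textbf{32} (1970), 69--78.

\bibitem{Ga} R. M. Gabriel, \emph{The rearrangement of positive Fourier
coefficients}, Proc. London Math. Soc. (2) \textbf{33} (1932), 32--51.

\bibitem{GR} B. Green and I. Z. Ruzsa, \emph{On the Hardy--Littlewood majorant
problem}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004), 511--517.

\bibitem{HL27} G. H. Hardy and J. E. Littlewood, \emph{Some new properties of
Fourier constants}, Math. Ann. \textbf{97} (1927), 159--209.

\bibitem{HL35} G. H. Hardy and J. E. Littlewood, \emph{Notes on the theory of series
(XIX): a problem concerning majorants of Fourier series}, Quart. J. Math.
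\textbf{6} (1935), 304--315.

\bibitem{HL48} G. H. Hardy and J. E. Littlewood, \emph{A new proof of a theorem on
rearrangements}, J. London Math. Soc. \textbf{23} (1948), 163--168.

\bibitem{JS} P. Jaming and C. Saba, \emph{From Ingham to Nazarov's inequality: a
survey on some trigonometric inequalities}, arXiv:2311.17714 (2023).

\bibitem{JP} M. Jevti\'c and M. Pavlovi\'c, \emph{On the solid hull of the Hardy
space $H^p$, $0<p<1$}, Michigan Math. J. \textbf{54} (2006), 439--446.

\bibitem{Ko} S. V. Konyagin, \emph{On a problem of Littlewood}, Izv. Akad. Nauk SSSR
Ser. Mat. \textbf{45} (1981), 243--265.

\bibitem{MPS} O. C. McGehee, L. Pigno and B. Smith, \emph{Hardy's inequality and the
$L^1$ norm of exponential sums}, Ann. of Math. (2) \textbf{113} (1981), 613--618.

\bibitem{MS} G. Mockenhaupt and W. Schlag, \emph{On the Hardy--Littlewood majorant
problem for random sets}, J. Funct. Anal. \textbf{256} (2009), 1189--1237.

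\bibitem{SL} \emph{The strong Littlewood conjecture for every $N$ and a simpler
inverse theorem}, preprint, arXiv:2612.39753 (2026).

\bibitem{Ze} D. Zelent, \emph{Stability of concentration in the Paley--Wiener
space}, arXiv:2610.01299 (2026).

\bibitem{Zy} A. Zygmund, \emph{Trigonometric Series}, 3rd ed., Cambridge University
Press, Cambridge, 2002.

\end{thebibliography}

\end{document}
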